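\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathrm H}
\newcommand{\F}{\mathcal F}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title[Projections in algebraic directions]{Absolutely continuous projections of
$\times p$-invariant Bernoulli measures in all algebraic irrational directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge2$ be an integer. We prove that a $\times p$-invariant Bernoulli measure
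on $\T^2$ of correlation dimension greater than $1$ has an $L^2$ projection in
every direction of algebraic irrational slope. Hence a $\times p$-invariant set of
finite type and dimension greater than $1$ projects to a set of positive length in
every such direction. The threshold is sharp, and neither ``algebraic'' nor
``irrational'' can be omitted. The theorem holds more generally for self-similar
measures on the line with ratio $1/p$, algebraic translations and no exact
overlaps. In contrast, we construct ergodic $\times p$-invariant measures of
dimension arbitrarily close to $2$ whose supports have null projections in all
algebraic directions.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Marstrand's projection theorem has two parts. For $\theta\in\R$, write
$P_\theta(x,y)=x+\theta y$. If $\mu$ is a compactly supported probability measure
on $\R^2$, then for almost every $\theta$,
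\begin{equation}\label{eq:marstrand}
\dim P_\theta\mu=\min\{1,\dim\mu\},\qquad\text{and}\qquad
P_\theta\mu\ll\operatorname{Leb}\ \text{ if }\dim\mu>1.
\end{equation}
When $\mu$ has finite $1$-energy, the density is in $L^2$ for almost every
$\theta$; see \cite[Chapter 9]{Mat}. A principle going back to Furstenberg says
that, for a measure of dynamical origin, the exceptional directions should have an
arithmetic explanation. For measures invariant under multiplication by $p$ on
$\T^2$, the evident resonances are the rational slopes.

The first part of \eqref{eq:marstrand} is well understood for such measures.
If $\mu$ is ergodic, it holds at every irrational slope \cite{JR}, and Algom
\cite{Alg} recently constructed examples of each dimension $s\in(0,1)$ for which
it holds at every rational slope as well. The second part is more delicate. It can
fail for a residual set of slopes, even for the natural measure on the
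Sierpi\'nski carpet \cite{SV}. For Bernoulli measures the exceptional set has
Hausdorff dimension zero \cite{SS}, but the proof of this fact does not decide
whether a given slope, say $\sqrt2$, is exceptional.

We show that, for Bernoulli measures of correlation dimension greater than $1$,
the rational slopes are the only algebraic slopes that can be exceptional.

\subsection{Main results}
Fix an integer $p\ge2$, and let $T_p$ be multiplication by $p$ on $\T^2$. Put
\[
\mathcal A_p=\{0,\dots,p-1\}^2,\qquad
\Pi(\omega)=\sum_{n\ge1}p^{-n}\omega_n\quad(\omega\in\mathcal A_p^{\N}).
\]
To apply $P_\theta$, we view sets and measures on $\T^2$ in the square $[0,1]^2$.
A probability vector $q$ on $\mathcal A_p$ defines the $T_p$-invariant
\emph{Bernoulli measure} $\mu=\Pi_*q^{\N}$. Its correlation dimension is
$-\log_p\sum_aq_a^2$.

\begin{thm}\label{thm:main}
Let $\mu=\Pi_*q^{\N}$, where $\sum_aq_a^2<1/p$. Then for every real algebraic
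irrational $\theta$, the measure $P_\theta\mu$ is absolutely continuous and its
density is in $L^2(\R)$.
\end{thm}

The threshold cannot be lowered. Indeed, the decomposition into cylinders shows
that an $L^2$ density would have squared norm at least a constant times
$(p\sum_aq_a^2)^n$ for every $n$. The hypotheses on $\theta$ are also needed. The
natural measure on the Sierpi\'nski carpet satisfies $\sum_aq_a^2=1/8<1/3$, yet
its projection is singular for $\theta=0$, and for uncountably many $\theta$ by
\cite{SV}.

If $q$ is uniform on a digit set $D$, then the hypothesis reads $|D|>p$, which is
the same as $\dim\mu>1$. This gives the following statement for sets.

\begin{cor}\label{cor:sets}
Let $\theta$ be a real algebraic irrational, and let $K$ be the image under $\Pi$
of a subshift of finite type. If $\dim_HK>1$, then $P_\theta K$ has positive
Lebesgue measure. In particular, if $K_1,K_2\subset[0,1]$ are missing digit sets in
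base $p$ and $\dim_HK_1+\dim_HK_2>1$, then $K_1+\theta K_2$ has positive Lebesgue
measure.
\end{cor}

Suppose that $K=\Pi(D^{\N})$, where $D$ is not contained in a line. If $|D|\le p$,
then $P_\theta K$ is null for every irrational $\theta$; in the critical case
$|D|=p$ this follows from the rationality of digit tiles \cite{LW}. So at an
algebraic irrational slope, $P_\theta K$ has positive length if and only if
$\dim_HK>1$.

We deduce Theorem~\ref{thm:main} from a result about self-similar measures on the
line. An iterated function system (IFS) has \emph{no exact overlaps} if distinct
words of the same length give distinct maps.

\begin{thm}\label{thm:line}
Let $\{x\mapsto(x+\tau_i)/p\}_{i\in\Lambda}$ be a finite IFS on $\R$ with algebraic
translations $\tau_i$ and no exact overlaps. Let $\nu$ be the self-similar measure
with positive weights $(q_i)_{i\in\Lambda}$, and assume that $\sum_iq_i^2<1/p$.
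Then
\[
\int_\R|\widehat\nu(\xi)|^2\log^A(2+|\xi|)\,d\xi<\infty
\qquad\text{for every }A>0.
\]
In particular, $\nu$ has a density in $L^2(\R)$.
\end{thm}

The dimension theorem of \cite{JR} applies to all ergodic measures. Our last result
shows that its analogue for absolute continuity is false, and that some hypothesis
like finite type is needed in Corollary~\ref{cor:sets}.

\begin{thm}\label{thm:null}
Let $\Theta\subset\R$ be countable and let $\varepsilon>0$. There is an ergodic
$T_p$-invariant probability measure $\mu$ on $\T^2$ with
$\dim\mu\ge2-\varepsilon$, such that $P_\theta(\operatorname{supp}\mu)$ is Lebesgue
null for every $\theta\in\Theta$.
\end{thm}

Our method leaves two natural problems open.

\begin{question}
Let $\mu$ be a Bernoulli measure with $\dim\mu>1$ but $\sum_aq_a^2\ge1/p$. Is
$P_\theta\mu$ absolutely continuous for every algebraic irrational $\theta$?
\end{question}

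\begin{question}
In Corollary~\ref{cor:sets}, must $P_\theta K$ contain an interval?
\end{question}

\subsection{Prior results and general context}
Hochman \cite{Hoc} determined the dimension of exponentially separated self-similar
measures on the line, and Shmerkin \cite{Shm19} determined their $L^q$ dimensions.
Both results apply to the measures in Theorem~\ref{thm:line}, and we use the second
one. For Hausdorff dimension, the separation assumption has now been removed
\cite{OAI1,KK26}. Such theorems allow subexponential errors, and so do not detect
absolute continuity.

Shmerkin \cite{Shm14} showed that the convolution of a measure of full dimension
with a measure of power Fourier decay is absolutely continuous. Combined with the
Erd\H{o}s--Kahane argument, this gives the zero-dimensional exceptional sets of
\cite{Shm14,SS}, which are the closest earlier results to Theorem~\ref{thm:main}.
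In a prescribed algebraic direction, power decay is tied to the open problem of
whether the base $p$ digits of an algebraic irrational change with positive
frequency. Varj\'u and Yu \cite{VY} obtained logarithmic Fourier decay for
non-Liouville slopes, which is too slow for Shmerkin's criterion. We use his device
of deleting a sparse set of digits, but we do not need power decay.

There are explicit absolute continuity results in other regimes. Those of Varj\'u
\cite{Var} and Kittle and Kogler \cite{KK24} require the similarity dimension to be
large. An arithmetic criterion for Bernoulli convolutions appears in \cite{OAI2}.
Jin and Sahlsten \cite{JS1,JS2} and Algom, Rodriguez Hertz and Wang \cite{ARW} prove
absolute continuity of prescribed projections using rotations, independent
contraction ratios, non-linearity or non-conformality. In those works
renormalization moves the direction of projection, and one averages over its orbit.
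Here the direction is fixed by renormalization, and the examples in
\cite{NPS,Rap,SV} indicate that its arithmetic has to enter.

That arithmetic is supplied by the $p$-adic subspace theorem. Applying it to sums of
a few powers of an integer is a well established method; see \cite{CZ,BE,Bil}.
Lemma~\ref{lem:dioph} below is a variant of those arguments. The main new
ingredients are Propositions~\ref{prop:code} and~\ref{prop:super}. The idea of
adding independent copies to increase entropy is in the spirit of Lindenstrauss,
Meiri and Peres \cite{LMP}.

\subsection{Proof sketch}
At a frequency $p^\ell x$ we have $|\widehat\nu(p^\ell x)|^2\le e^{-W(x)}$. Here the
\emph{weight} $W(x)$ is a sum of $\ell$ terms along the orbit of a point $xv$ under
multiplication by $p$ on a torus. A term is small only if the orbit is near $0$ at
that time. We call the other times \emph{active}. To bound the integral of
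$e^{-W}$, we show that the first $\ell$ digits of any random $x$ have entropy at most
$\gamma'\E W+O(\log\ell)$, where $\gamma'<1$. Shmerkin's theorem gives such a bound
with error $o(\ell)$. This is of no use for frequencies with few active times, and
these frequencies are the whole difficulty.

\medskip
\noindent\textbf{Step 1: the active times are spread out.}
Cut a long time window into $M$ equal cells. The subspace theorem shows that an
orbit which leaves $0$ early in the window is active in more than $M/10$ cells. As
$M$ is arbitrary, $W/\log\ell\to\infty$.

\medskip
\noindent\textbf{Step 2: locating the free digits.}
Apply Step 1 to the difference of two frequencies. It follows that if a window has
few active cells, then the digits at its beginning are determined by the earlier
digits, up to one bit. A telescoping count shows that, over all scales, the number
of remaining windows is a small multiple of $W$, plus $O(\log\ell)$. So at a small
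cost in entropy we can fix a set $B$ of times outside which all digits are forced.

\medskip
\noindent\textbf{Step 3: superposition.}
Now add many independent, randomly shifted copies of the frequency, until the active
times have small positive density. The shifted copies of $B$ rarely meet, so the sum
nearly determines the summands. Thus entropy and weight are both nearly additive.
For the sum, the error in Shmerkin's theorem is negligible compared with the weight.
Dividing by the number of copies gives the required bound.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and states the two theorems that we quote.
Section~\ref{sec:main} states three finite-scale inputs and derives
Theorems~\ref{thm:line} and~\ref{thm:main} and Corollary~\ref{cor:sets} from them.
The inputs are proved in Section~\ref{sec:inputs}, and Theorem~\ref{thm:null} in
Section~\ref{sec:null}.

\section{Preliminaries}\label{sec:prelim}

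Logarithms are natural unless a base is shown, and $\Ent$ denotes the Shannon entropy
of a discrete random variable. Intervals of times are intervals of integers. For
$z\in\R^d$, let $\|z\|$ be the distance from $z$ to $\Z^d$ in the supremum norm. In
Sections~\ref{sec:prelim}--\ref{sec:inputs}, implicit constants may depend on the IFS
and its weights. Let $\mathcal D_m$ be the partition of $\R$ into $p$-adic intervals
of length $p^{-m}$.

The first quoted theorem is the case $q=2$ of \cite[Theorem 6.2]{Shm19}. Its
hypothesis of exponential separation holds for algebraic systems without exact
overlaps, by \cite[Lemma 5.10]{Hoc}.

\begin{thm}[Shmerkin]\label{thm:shm}
Let $\{x\mapsto\lambda x+t_i\}$ be an IFS on $\R$ with $0<\lambda<1$, algebraic
parameters and no exact overlaps. Let $\nu'$ be the self-similar measure with weights
$(q_i')$. If $\sum_i(q_i')^2<\lambda$, then
$\sum_{I\in\mathcal D_m}\nu'(I)^2=p^{-m+o(m)}$ as $m\to\infty$.
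\end{thm}

The second is a special case of the $p$-adic subspace theorem \cite{Sch}; see also
\cite[Section 2]{Bil}. It is trivial for $n=1$.

\begin{thm}[Schmidt, Schlickewei]\label{thm:subspace}
Let $L_1,\dots,L_n$ be linearly independent linear forms in $n$ variables with real
algebraic coefficients. Let $\mathcal P$ be a finite set of primes and let
$\varepsilon>0$. Then all but finitely many non-zero $u\in\Z^n$ satisfying
\[
\prod_{i=1}^n\Bigl(|L_i(u)|\prod_{\varpi\in\mathcal P}|u_i|_\varpi\Bigr)
\le\bigl(\max_i|u_i|\bigr)^{-\varepsilon}
\]
lie in a finite union of proper subspaces of $\Q^n$.
\end{thm}

Let $\nu$ be as in Theorem~\ref{thm:line}, and put $\rho=\sum_iq_i^2$. Thus $\nu$ is
the law of $\sum_{n\ge1}p^{-n}\tau_{\omega_n}$, where the $\omega_n$ are independent
with law $(q_i)$. After translating $\nu$, we may assume that some $\tau_i$ is $0$.
The group generated by the $\tau_i$ is free abelian, of rank $d$ say. We have
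$d\ge2$. Indeed, otherwise the words of length $n$ give only $O(p^n)$ maps, whereas
$|\Lambda|\ge1/\rho>p$.

Let $v=(v_1,\dots,v_d)$ be a basis of this group. After rescaling $\nu$, we may assume
that $v_1=1$. Then $\vartheta:=v_2$ is an algebraic irrational. Write
$\tau_i=\langle w_i,v\rangle$ with $w_i\in\Z^d$, and define
\[
\psi(z)=\Bigl|\sum_iq_ie^{2\pi \mathrm i\langle w_i,z\rangle}\Bigr|^2,
\qquad z\in\R^d/\Z^d.
\]
The $w_i$ include $0$ and generate $\Z^d$. Hence $0\le\psi\le1$, and $\psi(z)=1$ only
for $z=0$.

Put $c_0=1/(5p)$. Given an integer $\ell\ge2$ and $x\in[0,1)$, call a time
$t\in[0,\ell)$ \emph{active} for $x$ if $\|p^txv\|>c_0$. Set
\[
a_t(x)=\fl{p^tx},\qquad
W(x)=-\sum_{t=0}^{\ell-1}\log\psi(p^txv),\qquad
S(x)=\#\{\text{active times}\}.
\]
The dependence on $\ell$ is suppressed. Since
$|\widehat\nu(\xi)|^2=\prod_{n\ge1}\psi(p^{-n}\xi v)$, there is $c_1>0$ such that
\begin{equation}\label{eq:weight}
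|\widehat\nu(p^\ell x)|^2\le e^{-W(x)}
\qquad\text{and}\qquad W(x)\ge c_1S(x).
\end{equation}
If $t$ is not active, then $\|p^{t+1}xv\|=p\|p^txv\|$. Therefore
$\|p^txv\|\le\frac12p^{t-t'}$, where $t'\ge t$ is the first time that is active or
equal to $\ell$. Summing gives
\begin{equation}\label{eq:l1}
\sum_{t=0}^{\ell-1}\|p^txv\|\le S(x)+1.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{The three inputs}
The following statements correspond to the three steps of the sketch.

\begin{lemma}\label{lem:many}
For every $A>0$ and all sufficiently large $\ell$, we have $S(x)\ge A\log\ell$ for
every $x\in[1/p,1)$.
\end{lemma}

\begin{proposition}\label{prop:code}
There is an absolute constant $C_0$ with the following property. For every
$\varepsilon>0$ there is $n_0\in\N$ such that, for every $\ell\ge2$, there is a Borel
map $R$ from $[0,1)$ to a finite set satisfying \textup{(a)} and \textup{(b)}.
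\begin{enumerate}
\item[\textup{(a)}] To each value $r$ of $R$ corresponds a set $B_r\subset[0,\ell)$,
which is a union of $b_r$ disjoint intervals of length at most $n_0$. For
$t\in[0,\ell)\setminus B_r$, the restriction of $a_{t+1}$ to $\{R=r\}$ is a function of
$a_t$.
\item[\textup{(b)}] For every random variable $X$ in $[0,1)$,
\[
\Ent(R(X))+\E\, b_{R(X)}\le\varepsilon\,\E S(X)+C_0\log\ell.
\]
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:super}
There is $\gamma\in(0,1)$ with the following property. For every $\varepsilon>0$ and
$n_0\in\N$ there is $C_1$, independent of $\ell$, such that the following holds. Let
$B\subset[0,\ell)$ be a union of $b$ disjoint intervals of length at most $n_0$. Let
$X$ be a random variable in $[0,1)$ such that $a_{t+1}(X)$ is almost surely a function
of $a_t(X)$ for each $t\in[0,\ell)\setminus B$. Then
\[
\Ent(a_\ell(X))\le\gamma\,\E W(X)+4b+\varepsilon\,\E S(X)+C_1.
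\]
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:line}}
Take $\gamma$ from Proposition~\ref{prop:super}, and put
$\varepsilon=(1-\gamma)c_1/10$. Let $n_0$ and $R$ be given by
Proposition~\ref{prop:code}. For a random variable $X$ in $[0,1)$, apply
Proposition~\ref{prop:super} conditionally on each value of $R(X)$. Using
\eqref{eq:weight} in the last line, we obtain
\begin{equation}\label{eq:entropy}
\begin{split}
\Ent(a_\ell(X))
&\le\Ent(R(X))+\gamma\,\E W(X)+4\,\E\, b_{R(X)}+\varepsilon\,\E S(X)+C_1\\
&\le\gamma\,\E W(X)+5\varepsilon\,\E S(X)+4C_0\log\ell+C_1\\
&\le\tfrac{1+\gamma}2\,\E W(X)+4C_0\log\ell+C_1.
\end{split}
\end{equation}

Let $I_\ell=\int_{1/p}^1e^{-W(x)}\,dx$, and let $X$ have density $e^{-W}/I_\ell$ on
$[1/p,1)$. Then $\E W(X)<\infty$, and the differential entropy of $X$ equals
$\E W(X)+\log I_\ell$. On an interval of length $p^{-\ell}$, differential entropy is at
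most $-\ell\log p$. Hence
\[
\E W(X)+\log I_\ell\le\Ent(a_\ell(X))-\ell\log p.
\]
Together with \eqref{eq:entropy} and \eqref{eq:weight}, this gives
\[
\log(p^\ell I_\ell)\le-\tfrac{1-\gamma}2\,c_1\E S(X)+4C_0\log\ell+C_1.
\]
By Lemma~\ref{lem:many}, for any $A>0$ the right side is at most $-(A+2)\log\ell$ once
$\ell$ is large. Thus, for large $\ell$,
\[
\int_{p^{\ell-1}}^{p^\ell}|\widehat\nu(\xi)|^2\,d\xi\le p^\ell I_\ell\le\ell^{-A-2}.
\]
Since $|\widehat\nu|$ is even and bounded, summing over $\ell$ proves the theorem. \qed

\subsection{Conclusion of the proof}
In Theorem~\ref{thm:main}, the measure $P_\theta\mu$ is self-similar for the maps
$x\mapsto(x+P_\theta a)/p$, where $a\in\mathcal A_p$ and $q_a>0$. Distinct words of
length $n$ give distinct points $\sum_{j\le n}p^{-j}\omega_j\in\Q^2$, and $P_\theta$ is
injective on $\Q^2$. So there are no exact overlaps, and Theorem~\ref{thm:line} applies.

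For Corollary~\ref{cor:sets}, note that the subshift has entropy greater than $\log p$.
Present it by a finite labelled graph in which distinct paths from a vertex have
distinct labels. Some irreducible component has entropy greater than $\log p$. Hence, for
some $n$, there are more than $p^n$ closed paths of length $n$ at one vertex. Their labels
form a digit set in base $p^n$, and the associated missing digit set lies in $K$. Apply
Theorem~\ref{thm:main} to its uniform Bernoulli measure, with $p^n$ in place of $p$. The
statement on sums is the case $K=K_1\times K_2$. \qed

\section{Locating the free digits, and superposition}\label{sec:inputs}

\subsection{The active times: proof of Lemma~\ref{lem:many}}
Apart from Theorem~\ref{thm:shm}, the next lemma is the only place where algebraicity is
used.

\begin{lemma}\label{lem:dioph}
Let $M\ge20$ be an integer. The following holds for every sufficiently large multiple
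$L$ of $M$. If $p^{-L/4}\le|y|\le1$, then more than $M/10$ of the $M$ intervals
\[
[iL/M,(i+1)L/M),\qquad0\le i<M,
\]
contain a time $t$ with $\|p^tyv\|>2c_0$.
\end{lemma}

\begin{proof}
Suppose that this fails for infinitely many $L$, with corresponding numbers $y$. Implicit
constants in this proof may depend on $M$.

For $z\in\{y,\vartheta y\}$, let $n_t(z)$ be a nearest integer to $p^tz$. The integers
$n_{t+1}(z)-pn_t(z)$ are bounded by $p$ in absolute value. They vanish when
$\|p^tyv\|\le2c_0$, because $2c_0<1/(2p)$. Put $U=n_L(y)$ and $V=n_L(\vartheta y)$. Then
\begin{equation}\label{eq:UV}
|U|\gtrsim p^{3L/4}\qquad\text{and}\qquad|\vartheta U-V|\lesssim1.
\end{equation}
In the identity
\[
n_L(z)=p^Ln_0(z)+\sum_{t=0}^{L-1}p^{L-t-1}\bigl(n_{t+1}(z)-pn_t(z)\bigr),
\]
group the terms according to the $M$ intervals. At most $M/10$ groups are non-zero. So,
with $N=\fl{M/10}+1$ and allowing zero terms,
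\[
U=u_1+\dots+u_N,\qquad V=u_{N+1}+\dots+u_{2N},\qquad u_j=p^{e_j}m_j,
\]
where $e_j\ge0$ and $m_j$ are integers, $|m_j|\lesssim p^{L/M}$, and $|u_j|\lesssim p^L$.
Since $2N/M\le3/10$,
\begin{equation}\label{eq:coefficients}
\prod_{j=1}^{2N}\max\{1,|m_j|\}\lesssim p^{3L/10}.
\end{equation}

Let $E\subset\Q^{2N}$ be a subspace of minimal dimension that contains the vector
$u=(u_j)$ for infinitely many $L$, and keep only these $L$. Choose a set $I$ of indices
such that $(u_i)_{i\in I}$ is a system of coordinates on $E$. On $E$ we then have
\[
U=\sum_{i\in I}\alpha_iu_i,\qquad V=\sum_{i\in I}\beta_iu_i,
\]
with fixed rational coefficients. By \eqref{eq:UV}, after passing to a subsequence there
is a fixed $i_0\in I$ with $\alpha_{i_0}\ne0$ and $|u_{i_0}|\gtrsim p^{3L/4}$. As
$\vartheta$ is irrational, $\vartheta\alpha_{i_0}-\beta_{i_0}\ne0$. Hence the forms
\[
L_{i_0}=\sum_{i\in I}(\vartheta\alpha_i-\beta_i)u_i,\qquad L_i=u_i\quad(i\in I,\ i\ne i_0)
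\]
are linearly independent.

Let $\mathcal P$ be the set of primes dividing $p$. Then
$\prod_{\varpi\in\mathcal P}|u_i|_\varpi\le p^{-e_i}$. By \eqref{eq:UV} and
\eqref{eq:coefficients},
\[
\prod_{i\in I}\Bigl(|L_i(u)|\prod_{\varpi\in\mathcal P}|u_i|_\varpi\Bigr)
\lesssim\frac1{|u_{i_0}|}\prod_{i\in I}|m_i|\lesssim p^{-9L/20}.
\]
For large $L$ this is at most $(\max_{i\in I}|u_i|)^{-1/3}$. Our vectors are unbounded,
so Theorem~\ref{thm:subspace} places infinitely many of them in a proper subspace of $E$.
This contradicts the choice of $E$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:many}]
Let $M$ be a multiple of $20$. Apply Lemma~\ref{lem:dioph} with $y=x$ and
$L=20^jM\le\ell$, where $j$ is large in terms of $M$. Only $M/20$ of the intervals in that
lemma meet $[0,L/20)$. So $[L/20,L)$ contains at least $M/20$ active times. These ranges
are disjoint as $j$ varies, whence
\[
S(x)\ge\frac M{20}\bigl(\log_{20}\ell-O_M(1)\bigr).
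\]
Since $M$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Locating the free digits: proof of Proposition~\ref{prop:code}}
Choose $M=2^g$ with $g\ge8$ and $640g/M\le\varepsilon$. Choose $n_0=2^{j_0}\ge M$ so large
that Lemma~\ref{lem:dioph} holds for all multiples $L\ge4n_0$ of $M$. Let $j_1\ge j_0$ be
minimal with $2^{j_1}\ge\ell$.

Consider a dyadic interval $J=[t,t+n)$ that meets $[0,\ell)$, where $n=2^j$ and
$j_0\le j\le j_1$. Its \emph{window} is $J^*=[t,t+4n)$. Divide the window into $M$ dyadic
\emph{cells} of length $2^{j-g+2}$. We call $J$ \emph{light} for $x$ if
$J^*\subset[0,\ell)$ and at most $M/20$ of these cells contain a time active for $x$.
Otherwise we call $J$ \emph{heavy} for $x$.

\medskip
\noindent\textbf{Step 1: light intervals carry one bit.}
Suppose that $J$ is light for both $x$ and $x'$, and that $a_t(x)=a_t(x')$. Put
$y=p^t(x-x')$, so that $|y|<1$. If $t+s\in J^*$ is active for neither point, then
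$\|p^syv\|\le2c_0$. The other times occupy at most $M/10$ cells. Lemma~\ref{lem:dioph},
with $L=4n$, therefore gives $|y|<p^{-n}$. Consequently
\begin{equation}\label{eq:onebit}
|a_{t+n}(x)-a_{t+n}(x')|\le1.
\end{equation}
So, among points for which $J$ is light, $a_{t+n}$ is determined by $a_t$ and the parity
of $a_{t+n}$.

\medskip
\noindent\textbf{Step 2: there are few heavy intervals.}
Fix $x$. Let $N_j$ be the number of dyadic intervals of length $2^j$ that contain an active
time. Then $0\le N_j\le S(x)$. We can write
\[
N_{j-g+2}-N_j=\sum_I\max\{k(I)-1,0\},
\]
where $I$ runs over the dyadic intervals of length $2^j$, and $k(I)$ counts the cells in $I$
that contain an active time.

Suppose that $J$ is heavy, has length $2^j$, and satisfies $J^*\subset[0,\ell)$. The four
intervals $I\subset J^*$ then contribute at least $M/20-4\ge M/40$ to this sum. Each $I$ lies
in at most four windows. So the number of such $J$ is at most
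\[
\frac{160}M\,(N_{j-g+2}-N_j).
\]
The sum of $N_{j-g+2}-N_j$ over $j_0\le j\le j_1$ telescopes, and is at most $gS(x)$. At each
scale, at most four further intervals are heavy because their windows leave $[0,\ell)$. Hence
the total number $h(x)$ of heavy intervals satisfies
\begin{equation}\label{eq:heavy}
h(x)\le\frac{160g}M\,S(x)+O(\log\ell),
\end{equation}
with an absolute implicit constant.

\medskip
\noindent\textbf{Step 3: the map $R$.}
Build a tree with root $[0,2^{j_1})$ by bisecting each heavy node of length greater than
$n_0$. Give each node one of four labels: disjoint from $[0,\ell)$; heavy; light with
$a_{t+n}(x)$ even; or light with $a_{t+n}(x)$ odd. Let $R(x)$ be this labelled tree. For a value
$r$ of $R$, let $B_r$ be the union of the heavy leaves, intersected with $[0,\ell)$, and let
$b_r$ be the number of heavy leaves.

Every time $s\in[0,\ell)\setminus B_r$ belongs to a light leaf $[t,t+n)$. On $\{R=r\}$, the value
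of $a_s$ determines $a_t$. By Step 1 it therefore determines $a_{t+n}$, and hence $a_{s+1}$. This
proves (a).

The tree has at most $2h(x)+1$ nodes. Listing the labels in depth-first order gives a prefix-free
code over four letters. Thus
\[
\Ent(R(X))\le(2\,\E h(X)+1)\log4.
\]
Since $b_{R(x)}\le h(x)$, the left side of (b) is at most $4\,\E h(X)+2$. Now (b) follows from
\eqref{eq:heavy} and the choice of $M$. \qed

\subsection{Superposition: proof of Proposition~\ref{prop:super}}
The function $\psi$ may have zeros, so we regularize the weight. For $0<\delta<1$, put
\[
f_\delta=-\log\frac{\psi+\delta}{1+\delta}.
\]
Then $f_\delta(0)=0$ and $0\le f_\delta\le-\log\psi$. Since $|\nabla\psi|\lesssim\sqrt\psi$, we also
have
\begin{equation}\label{eq:gradient}
|\nabla f_\delta|\lesssim\delta^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:additive}
There is $C$, independent of $\delta$ and $k$, such that for all $z_1,\dots,z_k\in\R^d$,
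\[
f_\delta(z_1+\dots+z_k)\le\sum_if_\delta(z_i)+C\delta^{-1/2}\sum_{i<j}\|z_i\|\,\|z_j\|.
\]
\end{lemma}

\begin{proof}
By induction and the triangle inequality, it suffices to treat $k=2$. Fix $r>0$ such that
$\psi\ge1/2$ on $\{\|z\|\le2r\}$. On this set the second derivatives of $f_\delta$ are bounded
uniformly in $\delta$. So, if $\|z_1\|,\|z_2\|\le r$, then
\[
f_\delta(z_1+z_2)-f_\delta(z_1)-f_\delta(z_2)+f_\delta(0)\lesssim\|z_1\|\,\|z_2\|.
\]
If instead $\|z_1\|>r$, then \eqref{eq:gradient} gives
\[
f_\delta(z_1+z_2)-f_\delta(z_1)\lesssim\delta^{-1/2}\|z_2\|
\lesssim\delta^{-1/2}\|z_1\|\,\|z_2\|.
\]
The case $\|z_2\|>r$ is symmetric.
\end{proof}

The next lemma is the form in which we use Theorem~\ref{thm:shm}. It defines the constant $\gamma$.

\begin{lemma}\label{lem:dense}
There is $\gamma\in(0,1)$ such that the following holds for every $\delta\in(0,1)$ and all $m$ that
are sufficiently large in terms of $\delta$. If $N\in\Z$ and $Z$ is a random variable in $[N,N+1)$,
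then
\[
\Ent(\fl{p^mZ})\le\gamma\sum_{t=0}^{m-1}\E f_\delta(p^tZv)+\frac{2\delta m}\rho.
\]
\end{lemma}

\begin{proof}
Since $\rho<1/p$, we can choose an integer $K\ge2$ with $\rho^{K-1}<p^{-K}$. Put $\gamma=1-1/K$. Let
$\omega_t,\omega_t'$ be independent letters with law $(q_i)$. For $E\subset[0,m)$, set
\[
\Delta_E=\sum_{t\in E}p^t(\tau_{\omega_t}-\tau_{\omega'_t}),\qquad
c(E)=\mathbb P(|\Delta_E|\le1).
\]
Then $\prod_{t\in E}\psi(p^txv)=\E\, e^{2\pi\mathrm ix\Delta_E}$. Majorize the indicator of $[N,N+1]$ by
a translate of a fixed non-negative integrable function whose Fourier transform is supported in
$[-1,1]$. This gives, uniformly in $N$,
\begin{equation}\label{eq:collision}
\int_N^{N+1}\prod_{t\in E}\psi(p^txv)\,dx\lesssim c(E).
\end{equation}
If $E'\subset E$, then by requiring $\omega_t=\omega_t'$ for $t\in E\setminus E'$ we see that
\begin{equation}\label{eq:delete}
c(E')\le\rho^{-|E\setminus E'|}c(E).
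\end{equation}

For $1\le r\le K$, let
\[
E_r=\{t\in[0,m):m-t\not\equiv r\bmod K\},
\]
and let $\nu_r$ be the law of $\sum_{n\ge1,\,n\not\equiv r}p^{-n}\tau_{\omega_n}$. As one of the
translations is $0$, the measure $\nu_r$ is self-similar for a subsystem of the $K$th iterate of our IFS.
The ratio of this subsystem is $p^{-K}$, and the squares of its weights sum to $\rho^{K-1}$. So
Theorem~\ref{thm:shm} applies. Up to an error $O(p^{-m})$, the variable $p^{-m}\Delta_{E_r}$ is
distributed as the difference of two independent samples from $\nu_r$. Therefore
\[
c(E_r)\lesssim\sum_{I\in\mathcal D_m}\nu_r(I)^2=p^{-m+o(m)}.
\]
Expanding the product and using \eqref{eq:collision} and \eqref{eq:delete}, we obtain
\[
\int_N^{N+1}\prod_{t\in E_r}\bigl(\psi(p^txv)+\delta\bigr)\,dx\le(1+\delta/\rho)^m\,p^{-m+o(m)}.
\]

Put $F(x)=\gamma\sum_{t<m}f_\delta(p^txv)$. Each $t$ lies in exactly $K-1$ of the sets $E_r$. Hence
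H\"older's inequality gives
\[
p^m\int_N^{N+1}e^{-F(x)}\,dx\le e^{\delta m/\rho+o(m)}.
\]
By \eqref{eq:gradient}, $F$ varies by $O(\delta^{-1/2})$ on each $I\in\mathcal D_m$. Jensen's inequality now
yields
\[
\Ent(\fl{p^mZ})-\E F(Z)
\le\log\sum_{\substack{I\in\mathcal D_m\\I\subset[N,N+1)}}e^{-\inf_IF}
\le\frac{\delta m}\rho+o(m)+O(\delta^{-1/2}).
\]
All error terms are uniform in $N$ and $Z$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:super}]
We may assume that $\E W(X)<\infty$. Let $\eta>0$ be small, with $2\eta p^{n_0}\le1$; it will be fixed at
the end in terms of $\varepsilon$ and $n_0$. Put $\delta=\eta^{4/3}$. Fix $m\ge\max\{n_0,1/\delta\}$ for
which Lemma~\ref{lem:dense} holds. If $\ell<m$, then $\Ent(a_\ell(X))\le m\log p$, which can be absorbed
in $C_1$. So assume that $\ell\ge m$.

\medskip
\noindent\textbf{Step 1: the superposition.}
Set
\[
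T=\ell-m+1,\qquad Q=\E S(X)+|B|+1,\qquad k=\max\{1,\fl{\eta T/Q}\}.
\]
Then
\begin{equation}\label{eq:k}
(k-1)Q/T\le\eta\qquad\text{and}\qquad T/k\le2Q/\eta.
\end{equation}
Let $X_1,\dots,X_k$ be copies of $X$, and let $s_1,\dots,s_k$ be uniform on $\{0,\dots,\ell-m\}$, all
independent. Define
\[
Z_i=p^{s_i}X_i,\qquad Z=Z_1+\dots+Z_k,\qquad
\mathbf Y=\bigl(\fl{p^mZ_1},\dots,\fl{p^mZ_k}\bigr).
\]
Let $\F$ be the $\sigma$-algebra generated by all the $s_i$ and $\fl{Z_i}$. By independence,
\[
\Ent(\mathbf Y\mid\F)=\frac kT\sum_{s=0}^{\ell-m}\Ent\bigl(a_{s+m}(X)\mid a_s(X)\bigr).
\]
Expand each term by the chain rule. All but at most $2m$ of the times in $[0,\ell)$ belong to exactly $m$ of
the intervals $[s,s+m)$. It follows that
\begin{equation}\label{eq:total}
\Ent(\mathbf Y\mid\F)\ge\frac{km}T\bigl(\Ent(a_\ell(X))-2m\log p\bigr).
\end{equation}

For $0\le j\le m$, let $r_i(j)$ be the least $r\ge0$ with $s_i+j+r\in B\cup\{\ell\}$. This depends only on
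$s_i$. Since the digits outside $B$ are forced, we have the following property:
\begin{equation}\label{eq:forced}
\text{given $\F$ and $\fl{p^jZ_i}$, the variable $Z_i$ lies in a known interval of length $p^{-j-r_i(j)}$.}
\end{equation}
Moreover, summing a geometric series for each element of $B\cup\{\ell\}$ gives
\begin{equation}\label{eq:distance}
\E\,p^{-r_i(j)}\le2(|B|+1)/T\le2Q/T.
\end{equation}

\medskip
\noindent\textbf{Step 2: the sum nearly determines the summands.}
We claim that
\begin{equation}\label{eq:decode}
\Ent\bigl(\mathbf Y\mid\F,\fl{p^mZ}\bigr)\le\frac{km}T\cdot3b.
\end{equation}
For each $i$ and each of the $b$ intervals $I$ forming $B$, consider the set $(I-s_i)\cap[0,m)$. If it is
non-empty, write it as $[j,j')$ and call $(i,j,j')$ a \emph{piece}. The list of pieces is $\F$-measurable.
Given $\F$, the integers $\fl{p^{j'}Z_i}$ attached to the pieces determine $\mathbf Y$. Reveal these integers
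one at a time, in increasing order of $j$.

When we reach the piece $(i,j,j')$, all pieces starting before $j$ have been revealed. So $\fl{p^jZ_{i'}}$ is
known for every $i'$. By \eqref{eq:forced} and the knowledge of $\fl{p^mZ}$, the variable
$Z_i=Z-\sum_{i'\ne i}Z_{i'}$ lies in a known interval of length at most
\[
p^{-m}+p^{-j}G_i(j),\qquad\text{where }G_i(j)=\sum_{i'\ne i}p^{-r_{i'}(j)}.
\]
As $j'\le m$ and $j'-j\le n_0$, there are at most $3+p^{n_0}G_i(j)$ possible values of $\fl{p^{j'}Z_i}$.

For fixed $j$, the variable $G_i(j)$ is independent of $s_i$. By \eqref{eq:k} and \eqref{eq:distance}, its
expectation is at most $2\eta$. Jensen's inequality therefore gives
\[
\E\bigl[\log(3+p^{n_0}G_i(j))\bigm|s_i\bigr]\le\log(3+2\eta p^{n_0})\le\log4.
\]
The pieces belonging to $i$ are determined by $s_i$, and their expected number is at most
$b(m+n_0)/T\le2bm/T$. Summing over the pieces proves \eqref{eq:decode}, since $2\log4<3$.

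\medskip
\noindent\textbf{Step 3: the entropy of the sum.}
By \eqref{eq:forced}, given $\F$ the variable $Z$ lies in a known interval of length $\sum_ip^{-r_i(0)}$. By
\eqref{eq:k} and \eqref{eq:distance}, this length has expectation at most $1+2\eta\le2$. Hence
$\Ent(\fl Z\mid\F)\le\log4$. Applying Lemma~\ref{lem:dense} conditionally on $\F$ and $\fl Z$, we get
\begin{equation}\label{eq:sum}
\Ent\bigl(\fl{p^mZ}\mid\F\bigr)\le\log4+\gamma\sum_{t=0}^{m-1}\E f_\delta(p^tZv)+\frac{2\delta m}\rho.
\end{equation}

Fix $0\le t<m$. The time $s_i+t$ is uniform on $T$ elements of $[0,\ell)$. From $0\le f_\delta\le-\log\psi$
and \eqref{eq:l1} we obtain
\[
\E f_\delta(p^tZ_iv)\le\E W(X)/T,\qquad\E\|p^tZ_iv\|\le Q/T.
\]
Also $\binom k2\le(k-1)^2$. Thus Lemma~\ref{lem:additive}, independence and \eqref{eq:k} give
\[
\E f_\delta(p^tZv)\le\frac kT\,\E W(X)+C\delta^{-1/2}\eta^2.
\]
Now $\delta^{-1/2}\eta^2=\delta$ and $\delta m\ge1$. So \eqref{eq:sum} becomes
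\begin{equation}\label{eq:sum2}
\Ent\bigl(\fl{p^mZ}\mid\F\bigr)\le\frac{km}T\,\gamma\,\E W(X)+C'\delta m,
\end{equation}
where $C'$ depends only on the IFS and its weights.

\medskip
\noindent\textbf{Step 4: conclusion.}
The entropy $\Ent(\mathbf Y\mid\F)$ is at most the sum of the left sides of \eqref{eq:decode} and
\eqref{eq:sum2}. Compare this with \eqref{eq:total}, and divide by $km/T$. By \eqref{eq:k},
\[
\Ent(a_\ell(X))\le\gamma\,\E W(X)+3b+2C'\eta^{1/3}Q+2m\log p.
\]
Finally, $Q\le\E S(X)+n_0b+1$. Choose $\eta$ so small that $2C'\eta^{1/3}\le\min\{\varepsilon,1/n_0\}$. The
proposition follows, with $C_1=2m\log p+1$.
\end{proof}

\section{Invariant sets with null projections}\label{sec:null}

We now prove Theorem~\ref{thm:null}. The construction imposes rare constraints on characters that are almost
constant along the fibres of the projections.

We may assume that $\Theta$ is non-empty. Let $\theta_1,\theta_2,\dots$ list its elements, each infinitely
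often. Choose integers $2\le N_1<N_2<\cdots$ such that, with $\delta_j=N_j^{-2}$,
\[
\sum_j\frac{\log(1/\delta_j)}{N_j}\le\varepsilon\log p.
\]
By Dirichlet's theorem there are $k_j=(u_j,u_j')\in\Z^2$ with $u_j\ge1$ and
$|u_j\theta_j-u_j'|\le\delta_jp^{-N_j}$. Define the closed sets
\[
F_j=\bigl\{z\in\T^2:\|p^r\langle k_j,z\rangle\|\le\delta_j\text{ for some }0\le r<N_j\bigr\}.
\]

\medskip
\noindent\textbf{Step 1: the projections are small.}
Let $z\in[0,1]^2$ and $0\le r<N_j$. The numbers $p^r\langle k_j,z\rangle$ and $p^ru_jP_{\theta_j}z$ differ by at
most $\delta_j$. So, if $z\in F_j$, then $\|p^ru_jP_{\theta_j}z\|\le2\delta_j$ for one of $N_j$ values of $r$.
The set $P_{\theta_j}[0,1]^2$ is an interval of length $1+|\theta_j|$. Therefore
\[
\operatorname{Leb}(P_{\theta_j}F_j)\le4N_j\delta_j(2+|\theta_j|)=\frac{4(2+|\theta_j|)}{N_j}.
\]
It follows that $F=\bigcap_jF_j$ has a null projection for every $\theta\in\Theta$.

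\medskip
\noindent\textbf{Step 2: an invariant measure on $F$.}
For $n\ge1$, let
\[
E_n=\bigl\{z\in\T^2:\|p^t\langle k_j,z\rangle\|\le\delta_j
\text{ whenever }1\le t\le n\text{ and }N_j\mid t\bigr\}.
\]
For each of these finitely many constraints, divide the circle into $N_j^2$ arcs of length $\delta_j$. This
partitions $\T^2$ into at most $\prod_j\delta_j^{-n/N_j}\le p^{\varepsilon n}$ sets. The difference of two points
in the same set lies in $E_n$. Hence $E_n$ has Haar measure at least $p^{-\varepsilon n}$.

Let $\lambda_n$ be the normalized restriction of Haar measure to $E_n$. It gives mass at most
$p^{-(2-\varepsilon)n}$ to each $p$-adic square of side $p^{-n}$. Lift $\lambda_n$ to $\mathcal A_p^{\N}$, average
it over its first $n$ shifts, and take a weak limit along a subsequence. By the standard argument in the proof of
the variational principle \cite[Theorem 8.6]{Wal}, the limit is shift invariant and has entropy at least
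$(2-\varepsilon)\log p$. The coding map is finite-to-one, so the image $\lambda$ of this limit in $\T^2$ has the
same entropy.

If $z\in E_n$ and $1\le t\le n-N_j$, then $T_p^tz\in F_j$, because $[t,t+N_j)$ contains a multiple of $N_j$. Since
$F_j$ is closed, $\lambda(F_j)=1$ for every $j$. Thus $\lambda$ has an ergodic component $\mu$ with $\mu(F)=1$ and
entropy at least $(2-\varepsilon)\log p$. Its support lies in $F$, and
\[
\dim\mu=h_\mu(T_p)/\log p\ge2-\varepsilon.
\]
This completes the proof of Theorem~\ref{thm:null}. \qed

\end{document}
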